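\documentclass[11pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\brk}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Gradient blow-up at the critical H\"older regularity for\\ dispersive and dissipative perturbations of the Burgers equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Burgers equation with a dispersive or dissipative term of order $\alpha\in(0,1)$. The fractional KdV, Whitham and fractal Burgers equations are examples. Oh and Pasqualotto constructed solutions whose gradient blows up while the $\cC^{1/(2k+1)}$ norm stays bounded, for the integers $k$ with $\frac1{2k+1}<1-\alpha$. For every $\alpha\in(0,1)$ we reach the scaling-critical exponent $1-\alpha$, starting from smooth compactly supported data. This exponent is the largest possible: among all singularities in the dissipative case, and among those with gradient of size $O((T-t)^{-1})$ in the dispersive case.

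In the dispersive case we construct infinitely many smooth self-similar profiles in which dispersion and nonlinearity balance, and prove that each is stable in finite codimension. In the dissipative case the solutions are found on the threshold between blow-up and regularity.
\end{abstract}

\section{Introduction}

This article concerns the regularity that an initially smooth solution can retain when its gradient blows up. We work with perturbations of order $0<\alpha<1$ of the inviscid Burgers equation. The main examples are the \emph{fractional KdV equations}
\begin{equation}\label{fkdv}\tag{fKdV}
\p_tu+u\p_xu+|D|^{\alpha-1}\p_xu=0,
\end{equation}
\emph{Whitham's equation}, for which $\alpha=\frac12$,
\begin{equation}\label{whitham}\tag{Whitham}
\p_tu+u\p_xu+\sqrt{\tfrac{\tanh D}{D}}\,\p_xu=0,
\end{equation}
and the \emph{fractal Burgers equations}
\begin{equation}\label{fb}\tag{fBurgers}
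\p_tu+u\p_xu+|D|^\alpha u=0.
\end{equation}

Oh and Pasqualotto \cite{OP} proved the following for a class containing all three. If $k\ge1$ is an integer and $\alpha<\frac{2k}{2k+1}$, then some smooth solution blows up at a finite time $T$, with $\|\p_xu\|_{L^\infty}\simeq(T-t)^{-1}$, and stays bounded in $\cC^{1/(2k+1)}$ but in no smaller H\"older space. Their hypothesis can be written as $\frac1{2k+1}<1-\alpha$. Here $1-\alpha$ is the exponent of the H\"older seminorm preserved by the scaling $u\mapsto\lambda^{\alpha-1}u(\lambda^\alpha t,\lambda x)$. Below this exponent the linear term is negligible at small scales, and the singularity is one of the Burgers equation. The exponents obtained in this way never exceed $\frac13$ and never reach $1-\alpha$.

We show that $1-\alpha$ is attained in the whole range $0<\alpha<1$, and that it is the natural limit.

\subsection{First statement of the main result and discussion}

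We call $R=R(D)$ a \emph{multiplier of order} $a\in(0,1)$ if, for all $\xi\ne0$ and $j\ge0$,
\begin{equation}\label{symb}
R(-\xi)=\overline{R(\xi)},\qquad \re R(\xi)\ge0,\qquad |\p_\xi^jR(\xi)|\le C_j|\xi|^{a-j}.
\end{equation}
Let $0<\beta<\alpha<1$, let $R$ be a multiplier of order $\beta$, and consider real solutions on the line of
\begin{equation}\label{eq}
\p_tu+u\p_xu+\Gamma u+Ru=0,\qquad
\Gamma=\begin{cases}|D|^{\alpha-1}\p_x&\text{(the \emph{dispersive case})},\\ |D|^\alpha&\text{(the \emph{dissipative case})}.\end{cases}
\end{equation}
Equations \eqref{fkdv} and \eqref{fb} have $R=0$, and \eqref{whitham} is of this form for any $\beta\in(0,\frac12)$.

\begin{theorem}\label{main}
Let $0<\alpha<1$.
\begin{enumerate}
\item There is $u_0\in C_c^\infty(\R)$ whose solution of \eqref{eq} blows up at a finite time $T$, with
\[
\sup_{t<T}\|u(t)\|_{\cC^{1-\alpha}}<\infty,\qquad \sup_{t<T}\|u(t)\|_{\cC^\sigma}=\infty\quad\text{for every }\sigma>1-\alpha.
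\]
In the dispersive case, moreover, $\|\p_xu(t)\|_{L^\infty}\simeq(T-t)^{-1}$.
\item Conversely, let a smooth solution on $[0,T)$, $T<\infty$, be bounded in $\cC^\sigma$ for some $\sigma>1-\alpha$. In the dispersive case assume also that $\|\p_xu(t)\|_{L^\infty}\lesssim(T-t)^{-1}$. Then $u$ extends smoothly past $T$.
\end{enumerate}
\end{theorem}

Thus a blow-up that is bounded in $\cC^\sigma$ (at the rate of \cite{OP}, in the dispersive case) exists if and only if $\sigma\le1-\alpha$. For $\sigma=\frac1{2k+1}$ the sharp condition is $\alpha\le\frac{2k}{2k+1}$, endpoint included. Theorem~\ref{precise} describes the dispersive singularities in detail.

\begin{remark}[The class of equations]
In \cite{OP} only upper bounds on the symbols are assumed, and no derivative bounds are needed near $\xi=0$. Some assumption on the principal part is unavoidable here. The Burgers equation satisfies those upper bounds for every $\alpha$, and none of its singularities is milder than $\cC^{1/3}$.
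\end{remark}

\begin{remark}[The sign of the initial data]
In the dispersive case the data may be taken of either sign and of arbitrarily large mass. For \eqref{whitham} the singularity is an upward cusp $|x|^{1/2}$, the form that Klein and Saut \cite[Conjecture~3]{KS} predicted for large positive data.
\end{remark}

\begin{remark}[What is not proved]
We prove stability only in finite codimension. The questions raised in \cite{OP} about \emph{stable} blow-up, for \eqref{fkdv} with $\alpha\ge\frac23$ and for the $|x|^{1/2}$ cusp of \eqref{whitham}, are not settled here. The rate assumption in part~2 can be relaxed (Lemma~\ref{optimal}), but we do not know whether it can be removed. In the dissipative case we obtain neither a rate nor a profile.
\end{remark}

\subsection{Prior works}

\begin{itemize}
\item {\bf Wave breaking.} Singularity formation for \eqref{fkdv} and \eqref{whitham} was proved in \cite{CCG,HT,Hur,SW1}; see \cite{BNR} for recent criteria. Precise descriptions were given by Yang \cite{Yang} for the Burgers--Hilbert equation, in \cite{OP} for all orders below one, and by Saut--Wang \cite{SW2} for negative orders. These descriptions all use Burgers profiles.

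\item {\bf Weak dissipation.} Blow-up for \eqref{fb} is due to \cite{ADV,DDL,KNS}, and singularities of Burgers type were constructed in \cite{CMP,OP}. For \eqref{fb}, part~2 of Theorem~\ref{main} is the known criterion coming from Constantin--Wu \cite{CW} and Silvestre \cite{Sil}. Part~1 shows that this criterion fails at the endpoint $L^\infty_t\cC^{1-\alpha}$ for every $\alpha\in(0,1)$.

\item {\bf Highest waves.} Steady waves with a cusp $|x|^{1-\alpha}$ were constructed by Ehrnstr\"om--Wahl\'en \cite{EW} and Hildrum--Xue \cite{HX}. The homogeneous solution that models the crest appears in Ehrnstr\"om--M{\ae}hlen--Varholm \cite{EMV}. The smooth steady solution of Section~\ref{sec:inner} is the analogue of the almost highest water wave of Longuet-Higgins--Fox \cite{LF}.

\item {\bf Self-similar constructions.} Profiles obtained by matching the oscillating tail of a steady state with a singular solution are known for the supercritical heat equation \cite{BQ,CRS}. We borrow this scheme. Our profile equation is nonlocal and quasilinear and has a sonic point, so the ODE arguments have to be replaced. Our stability argument combines accretivity modulo compact operators with topological shooting, as in \cite{MRRS}; see also \cite{CMM,OP}.
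\end{itemize}

\subsection{Strategy of the proof}

\begin{enumerate}
\item \emph{The almost highest wave.} Equation \eqref{fkdv} has a singular steady solution $-c|x|^{1-\alpha}$. We find a smooth steady solution $-f$ which oscillates about it at infinity, periodically in $\log|x|$ and with decaying amplitude.
\item \emph{The outer problem.} We linearize the self-similar equation at the singular solution. The Mellin transform turns it into a difference equation. The argument principle shows that at most one phase of the oscillation, up to sign, is compatible with smoothness at the sonic point.
\item \emph{Gluing.} We use $-\lambda^{1-\alpha}f(y/\lambda)$ as an approximate profile and solve the equation up to one Lagrange multiplier. As $\lambda\to0$ the phase rotates, and the multiplier changes sign infinitely often.
\item \emph{Optimality.} A $\cC^\sigma$ bound with $\sigma>1-\alpha$ makes the normal form correction to the $H^2$ energy small at high frequencies.
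\item \emph{Dissipation.} We bound the critical norm, for $t\le\frac12$, of solutions that survive until time $1$. Solutions of small amplitude cannot blow up between the times $\frac14$ and $1$. Hence the bound passes to a limit of surviving solutions that itself blows up.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:precise} states the dispersive result precisely and reduces it to two lemmas. Section~\ref{sec:mult} collects the linear tools. The first lemma is proved in Sections~\ref{sec:inner} and~\ref{sec:glue}, and the second in Section~\ref{sec:shoot}. Section~\ref{sec:opt} proves optimality in the dispersive case, and Section~\ref{sec:diss} treats the dissipative case.

\section{Preliminaries}\label{sec:prel}

\subsection{Notation and conventions}
We write $\brk y=(1+y^2)^{1/2}$, and $[\cdot]_{\cC^\sigma}$ for the H\"older seminorm. The letter $\eta$ denotes small positive numbers. Fix an integer $m\ge10/\alpha$ and a number $0<\epsilon<\frac14\min\{\beta,1-\alpha\}$, with $\epsilon<1-2\alpha$ if $\alpha<\frac12$. Set
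\[
\nu=1-\alpha,\quad b=\tfrac1\alpha,\quad p_*=\tfrac\alpha2-1,\quad p_0=-\nu+\epsilon,\quad p_1=\nu+\epsilon,\quad d=\nu-p_*=2\nu+\tfrac\alpha2.
\]

A smooth solution of \eqref{eq} means one in $C([0,T);H^\infty)$. We use the standard local theory. The solution depends continuously on the data, its lifespan is lower semicontinuous, its $L^2$ norm does not increase, and it continues as long as $\int\|\p_xu\|_{L^\infty}dt$ is finite.

By a dyadic decomposition of the symbol, a multiplier of order $a$ has the form
\begin{equation}\label{kernel}
Rw(y)=\int k(y-z)\big(w(z)-w(y)\big)\,dz,\qquad |\p^jk(z)|\lesssim_j|z|^{-1-a-j}.
\end{equation}
On spaces of growing functions, $w=O(|z|^p)$ with $p<1+a$, we subtract $1_{|z|>1}k(-z)w(z)$ from the integrand. When both versions converge, they differ by a constant. We write $F\equiv G$ if $F-G$ is independent of the space variable.

Sections \ref{sec:precise}--\ref{sec:opt} concern the dispersive case. There we multiply $u$ and $t$ by positive constants so that the principal part becomes
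\[
L=\p_xK,\qquad Kw=|x|^{-\alpha}*w.
\]
This is a multiplier of order $\alpha$, with $k(z)=-\alpha\operatorname{sgn}(z)|z|^{-1-\alpha}$.

\subsection{The equation in self-similar variables}
Put $A=b(y\p_y-\nu)$. A \emph{profile} is a solution of
\begin{equation}\label{profile}
AU+UU'+LU\equiv0.
\end{equation}
Given a profile, a time $T>0$ and a solution $u$, define $x_0(t)$ by $x_0(0)=0$ and $\dot x_0=u(t,x_0)-(T-t)^{b\nu}U(0)$. Define $W$ by
\begin{equation}\label{ss}
s=-\log(T-t),\qquad y=\frac{x-x_0(t)}{(T-t)^b},\qquad u=\dot x_0+(T-t)^{b\nu}\big(U(y)+W(s,y)\big).
\end{equation}
Since $b\nu=b-1$, equation \eqref{eq} gives
\begin{equation}\label{Weq}
\p_sW+AW+(UW)'+LW+WW'+R_s(U+W)\equiv0,\qquad W(s,0)=0.
\end{equation}
Here $R_s=e^{-s}R(e^{bs}D)$ has order $\beta$, and its constants in \eqref{symb} are $O(e^{-\mu s})$, where $\mu=1-b\beta>0$.

\subsection{Function spaces}
Let $\cH^j$ be the Hilbert space with norm
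\[
\|w\|_j^2=\sum_{i\le j}\int\brk y^{2(i-p_1)-1}|\p^iw|^2\,dy.
\]
It contains the constants, $C_c^\infty$ is dense in it, and $|\p^iw|\lesssim\brk y^{p_1-i}\|w\|_j$ for $i<j$. For $0\le\lambda\le1$ we put $r=(\lambda^2+y^2)^{1/2}$ and use the local norms
\[
[w]_j(y)=\|w(y+r\,\cdot)\|_{H^j(-\frac14,\frac14)},\qquad [w]^*_j(y)=\|w(y+r\,\cdot)\|_{H^j(-\frac12,\frac12)}.
\]
Finally, $w=\cO(x^p)$ means that $(x\p_x)^jw=O(x^p)$ as $x\to+\infty$, for every $j$.

\section{Precise formulation in the dispersive case and reduction to two lemmas}\label{sec:precise}

Let
\begin{equation}\label{cdef}
c=\int_0^\infty\big(|1-y|^{-\alpha}-(1+y)^{-\alpha}\big)y^{-\alpha}\,dy,\qquad f_*(x)=c|x|^\nu.
\end{equation}
Then $f_*f_*'=Kf_*'$, so $-f_*$ is a singular steady solution when $R=0$.

\begin{lemma}[Profile lemma]\label{profiles}
There is a sequence of smooth profiles $U$ with the following properties.
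\begin{enumerate}
\item $|\p^jU|\lesssim_{j,U}\brk y^{\nu-j}$ for all $j$, and $|y|^{-\nu}U(y)\to-c_\pm<0$ as $y\to\pm\infty$.
\item The function $by+U$ has exactly one zero (the \emph{sonic point}), where its derivative exceeds $\frac12$.
\item Along the sequence, $c_\pm\to c$ and $\|U'\|_{L^\infty}\to\infty$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Shooting lemma]\label{shoot}
For each of these profiles there are $\gamma\in(0,\mu)$, $\eta_0>0$ and a finite-dimensional space $E\subset C_c^\infty$ with the following property. Let $T>0$ and $\tilde u_0\in C_c^\infty$, let $W_0$ correspond to $\tilde u_0$ under \eqref{ss} at $t=0$, and assume $\|W_0\|_{m+1}+T^\mu\le\eta_0$. Then there is $e\in E$ with $\|e\|_m\le1$ such that the solution with datum $\tilde u_0+T^{b\nu}e(x/T^b)$ exists on $[0,T)$ and satisfies $\|W(s)\|_{m+1}\lesssim_T\exp(-\gamma s)$.
\end{lemma}

Lemma~\ref{shoot} is what we mean by stability in finite codimension.

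\begin{theorem}[Precise formulation]\label{precise}
Let $U$ be one of the profiles of Lemma~\ref{profiles}, let $u_1\in C_c^\infty$ and let $\delta>0$. There is $u_0\in C_c^\infty$, with $|u_0-u_1|\le\delta$ and $u_0=u_1$ for $|x|\ge\delta$, whose solution blows up at a time $T<\delta$ as follows.
\begin{enumerate}
\item $\|(T-t)\p_xu(t,x_0(t)+(T-t)^b\,\cdot)-U'\|_{L^\infty}\lesssim(T-t)^\gamma$.
\item $|\p_xu(t,x)|\lesssim|x-x_0(t)|^{-\alpha}$, and $u$ is bounded in $\cC^{1-\alpha}$. For $\nu<\sigma\le1$ we have $[u(t)]_{\cC^\sigma}\simeq(T-t)^{-(\sigma-\nu)/\alpha}$ as $t\to T$.
\item As $t\to T$, $x_0(t)$ tends to a point $x_+$ and $u(t)$ converges locally uniformly. For some $p>1-\alpha$,
\[
u(T,x_++x)=u(T,x_+)-c_\pm|x|^{1-\alpha}+O(|x|^p)\qquad\text{as }x\to0^\pm.
\]
\end{enumerate}
\end{theorem}

This contains part~1 of Theorem~\ref{main} in the dispersive case.

\begin{proof}[Proof of Theorem~\ref{precise} assuming Lemmas~\ref{profiles} and~\ref{shoot}]
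Let $\chi$ be a cutoff equal to $1$ near $0$, with support small in terms of $\delta$. Put $\tilde u_0=u_1+\chi T^{b\nu}U(x/T^b)$. Then
\[
W_0(y)=T^{-b\nu}\big(u_1(T^by)-u_1(0)\big)-\big(1-\chi(T^by)\big)U(y),
\]
so $\|W_0\|_{m+1}\lesssim T^{b\epsilon}$. For small $T$, Lemma~\ref{shoot} gives $u_0$ and statement~1. From now on constants may depend on $T$.

Let $w(t,x)=(T-t)^{b\nu}W(s,x/(T-t)^b)$. By \eqref{Weq}, the inequality $2p_1-1<\nu$ and \eqref{mapping} below, $|\p_y(\p_sW+AW)|\lesssim e^{-\gamma s}\brk y^{\nu-1}$. For $\nu\le p\le1$ this gives
\[
|\p_t\p_xw|\lesssim(T-t)^{\gamma-2}|y|^{p-1}=(T-t)^{\gamma-1-b(p-\nu)}|x|^{p-1}.
\]
Also $|\p_xw(0,x)|\lesssim\brk x^{\nu-1}$. Hence $|\p_xw|\lesssim|x|^{p-1}$, uniformly in $t$, whenever $0\le b(p-\nu)<\gamma$.

The choice $p=\nu$ gives $|\p_xu|\lesssim|x-x_0|^{-\alpha}$, which bounds $[u]_{\cC^\nu}$. Together with the $L^2$ bound, this bounds $u$, and hence $\dot x_0$. The upper bound on $[u]_{\cC^\sigma}$ follows by interpolation, and the lower bound from statement~1. Since $\p_tu$ is bounded in $H^{-1}$ and $u$ is bounded in $\cC^\nu$, $u(t)$ converges locally uniformly. Finally,
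\[
u(t,x_0+x)-u(t,x_0)=(T-t)^{b\nu}\big(U(x/(T-t)^b)-U(0)\big)+w(t,x).
\]
Take $p$ slightly larger than $\nu$ and let $t\to T$ to obtain statement~3.
\end{proof}

\section{Lemmas on Fourier and Mellin multipliers}\label{sec:mult}

\subsection{Weighted estimates}

\begin{lemma}\label{local}
Let $R$ have order $a$, and let $a<p<1+a$. Uniformly in $\lambda\in[0,1]$,
\[
[Rw]_j\lesssim r^{-a}[w]^*_{j+a}+(r^{p_0-a}+r^{p-a})\sup\frac{|w|}{r^{p_0}+r^p}.
\]
If $|w|\lesssim r^{p_0}$ and no subtraction is made in \eqref{kernel}, the terms $r^{p-a}$ and $r^p$ may be omitted.
\end{lemma}

\begin{proof}
Split $w$ with a cutoff adapted to the larger interval. The near part is handled by $R:H^{j+a}\to H^j$ and scaling. On the far part, the subtracted kernel and its $r\p_y$ derivatives are
\[
O\Big((\min\{r,1\}+|z|)^{-1-a}\,\frac{1+r}{1+r+|z|}\Big).
\]
Without the subtraction they are $O((r+|z|)^{-1-a})$. Integrate in $z$, using $-1<p_0<0$.
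\end{proof}

For $a\in\{\alpha,\beta\}$, the choice $\lambda=1$, $p=\nu+a$ gives
\begin{equation}\label{mapping}
[Rw]_j\lesssim\brk y^\nu\|w\|_{j+1},\qquad\text{and so}\qquad\|Rw\|_j\lesssim\|w\|_{j+1}.
\end{equation}
An equation $Pw'+qw+Lw=F$ can be solved for $w'$ wherever $|P|\gtrsim r^\nu$. By Lemma~\ref{local}, each such step gains $\nu$ derivatives, with scale-invariant bounds. We call this \emph{ellipticity}. At a zero of $P$ we use an energy estimate instead.

\begin{lemma}\label{energy}
Let $j\ge4$. Suppose that $P-by$ and $\brk y(q+b\nu)$ lie in $\cH^j$, that $P$ has only one zero, and that $(j-\frac12)P'+q>0$ there. Let $\cL=P\p_y+q+L$, with domain $\{w\in\cH^j:\cL w\in\cH^j\}$. Then $\cH^j$ has an equivalent inner product with the following properties.
\begin{enumerate}
\item For $w\in\cH^{j+1}$, $|(\phi w',w)|\lesssim\|\phi\|_j\|w\|_j^2$ and $(R_sw,w)\ge-Ce^{-\mu s}\|w\|_j^2$.
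\item There are $\delta,C>0$ such that, on the domain of $\cL$,
\begin{equation}\label{garding}
(\cL w,w)\ge\delta(w,w)-C\|\brk y^{-2}w\|_{L^2}^2.
\end{equation}
The same inner product and constants serve for all small perturbations of $P$ and $\brk yq$ in $\cH^j$.
\item For some compact operator $\mathcal K$, $-(\cL+\mathcal K)$ generates a strongly continuous semigroup of norm at most $e^{-\delta s}$. In particular, $\cL$ is Fredholm of index zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=\brk y^{-p_1-1/2}$ and $\varpi=h\brk y^j\rho$, where $h>0$ is smooth and $h'$ has compact support. Set
\[
(w,v)=\int\rho^2wv+\int\varpi^2\,\p^jw\,\p^jv.
\]
We first take $w\in C_c^\infty$. The estimates extend to $\cH^{j+1}$ by density.

\step{Step 1: multipliers.} If $R$ has order $a\in\{\alpha,\beta\}$, then
\[
\varpi\p^jRw-R(\varpi\p^jw)=\int k(y-z)\big(\varpi(y)-\varpi(z)\big)\p^jw(z)\,dz.
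\]
Split the integral smoothly into the regions $\brk z\ge\brk y/4$ and $\brk z\le\brk y/2$. In the first, the kernel acting on $\varpi\p^jw$ is $O(|y-z|^{-a}\brk z^{-1})$. Its dyadic pieces are compact on $L^2$ and have summable norms. In the second, integrate by parts $j$ times in the term containing $\varpi(y)$. This leaves kernels $O(\brk y^{-1-a})$ acting on $\rho w$ and $\varpi\p^jw$, and these are Hilbert--Schmidt. So the left side is compact from $\cH^j$ to $L^2$. By \eqref{mapping}, so is $w\mapsto\rho Rw$. Since $\re R(\xi)\ge0$, the estimate for $R_s$ follows.

A compact map $\cH^j\to L^2$ is bounded by $\eta\|w\|_j+C_\eta\|\brk y^{-2}w\|_{L^2}$ for every $\eta>0$. As $L$ is skew-adjoint on $L^2$, the term $(Lw,w)$ is therefore harmless in \eqref{garding}.

\step{Step 2: transport.} The estimate for $\phi w'$ follows from the Leibniz rule and one integration by parts, since $p_1<1$. In the same way, up to terms containing a compact map,
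\[
(Pw'+qw,w)=\int\Big(q-\tfrac12P'-P\frac{\rho'}\rho\Big)\rho^2w^2+\int\Big(q+(j-\tfrac12)P'-P\frac{\varpi'}\varpi\Big)\varpi^2|\p^jw|^2.
\]
Both brackets tend to $b(p_1-\nu)>0$ at $\pm\infty$, and the second is positive near the zero of $P$. On the remaining compact set we make it positive by taking $h'/h$ large, with sign opposite to that of $P$. This proves \eqref{garding} on $\cH^{j+1}$. Small perturbations of the coefficients are absorbed by statement~1 and the product estimate.

\step{Step 3: the domain.} Let $\Lambda$ be large and $F\in\cH^j$. The Lax--Milgram lemma gives $w_\eta\in\cH^{j+1}$ with
\[
\eta(w_\eta,v)_{\cH^{j+1}}+((\cL+\Lambda)w_\eta,v)=(F,v)\qquad\text{for all }v\in\cH^{j+1}.
\]
The $w_\eta$ are bounded in $\cH^j$. Let $w$ be a weak limit as $\eta\to0$. Then $G=(\cL+\Lambda)w-F\in\cH^{j-1}$ solves $(-1)^j\p^j(\varpi^2\p^jG)+\rho^2G=0$. By interior regularity $G\in\cH^j$, and hence $G=0$. Taking $v=w_\eta$ and passing to the limit gives \eqref{garding} for $w$. Every element of the domain arises in this way, because Steps 1 and 2 in $\cH^{j-1}$ show that $\cL+\Lambda$ is injective on $\cH^j$. Finally, define $\mathcal K$ by $(\mathcal Kw,v)=C\int\brk y^{-4}wv$ and apply the Lumer--Phillips theorem.
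\end{proof}

\subsection{Mellin symbols}
We say that even functions have parity $0$ and odd functions parity $1$, and identify both with their restrictions to $x>0$. On parity $j$, $K$ has the positive kernel
\[
K_j(x,y)=|x-y|^{-\alpha}+(-1)^j(x+y)^{-\alpha}=2\sum_{n=j,j+2,\dots}a_n\frac{\min\{x,y\}^n}{\max\{x,y\}^{n+\alpha}},\qquad a_n=\binom{n+\alpha-1}{n}.
\]
Put $\rho_n=n+\frac\alpha2$ and $\gamma_n=4\rho_na_n\simeq\brk n^\alpha$. For $|\re p-p_*|<\rho_j$, termwise integration gives $K_jx^p=M_j(p)x^{p+\nu}$, where
\begin{equation}\label{series}
M_j(p)=\sum_{n=j,j+2,\dots}\frac{\gamma_n}{\rho_n^2-(p-p_*)^2}.
\end{equation}
The series is meromorphic in the plane. The integral \eqref{kernel} for $L$ applied to a power is analytic in the exponent, and $L=\p K=K\p$. Hence
\begin{equation}\label{shift}
(p+\nu)M_j(p)=pM_{1-j}(p-1).
\end{equation}
By \eqref{cdef}, $c=M_1(-\alpha)$. Then \eqref{shift} gives $M_0(\nu)=c/2$ and $M_0(0)=M_1(1)=0$.

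The linearized steady operator at $-f_*$ is
\[
\cM w=Lw-(f_*w)'\qquad(x\ne0).
\]
It reverses parity. For $-1<\re p<1+\alpha$ it maps $x^p$ of parity $j$ to $D_j(p)x^{p-\alpha}$, where
\[
D_j(p)=(p+\nu)\big(M_j(p)-c\big).
\]
For $j=1$ and $\re p\ge\alpha$ this holds modulo constants, and $p=\alpha$ is excluded. The simple pole of $D_1$ at $\alpha$ is the only pole of $D_0$ or $D_1$ in this strip. We use the Mellin transform $\tilde w(p)=\int_0^\infty w(x)x^{-p-1}dx$.

\begin{lemma}\label{roots}
\begin{enumerate}
\item $\im M_j(p)$ has the sign of $\re(p-p_*)\im p$. In vertical strips, $M_j\to0$ and $\im M_j=o(1/|\im p|)$ as $|\im p|\to\infty$.
\item In $-1<\re p\le\nu$, the zeros of $D_0$ are $p_*\pm i\omega$ for some $\omega>0$, and those of $D_1$ are $-\nu,-2\nu,-\alpha$, listed with multiplicity.
\item For $-\nu<p\le p_0$ we have $M_0(p)<c$. Moreover $M_1(p)>c$ if $\alpha\ge\frac12$, and $M_1(p)<c$ if $\alpha<\frac12$.
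\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=p-p_*$. Statement~1 follows from \eqref{series} and $\im M_j=\im(z^2)\sum\gamma_n|\rho_n^2-z^2|^{-2}$. So $M_j=c$ forces $z^2$ to be real. Between its poles, $M_j$ has positive derivative with respect to $z^2$.

The point $p=-\alpha$ corresponds to $z_1=1-\frac{3\alpha}2$, and $p=-2\nu$ to $-z_1$. Since $|z_1|<1$, we have $\rho_{n+1}^2-z_1^2>\rho_n\rho_{n+1}$. Also $a_{n+1}<a_n$. Comparing the series term by term gives $c=M_1(-\alpha)<M_0(p_*)$. Hence $M_0=c$ at exactly one value $z^2<\rho_0^2$, and this value is negative. The identities $M_0(\nu)=c/2$ and $M_1(1)=0$ exclude roots between the first positive pole in $z$ and $p=\nu$. The remaining assertions follow from the monotonicity and the choice of $\epsilon$.
\end{proof}

\begin{lemma}\label{asymp}
Let $w$ be locally bounded and of parity $j$, with $w=\cO(x^\sigma)$, where $\sigma<\nu$ if $j=0$ and $\sigma<0$ if $j=1$. Suppose that $\cM w=(Vw)'$ for large $x$, where $V=\cO(x^{\nu-\eta})$. Then either $w=\cO(x^{\sigma'})$ for all $\sigma'>-1$, or
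\[
w=\zeta+\cO(x^{\sigma'-\eta'})
\]
for some $\sigma'>-1$ and $\eta'>0$. Here $\zeta\ne0$ is a combination of the powers $x^p$ with $D_j(p)=0$ and $\re p=\sigma'$, with logarithmic factors at multiple zeros.
\end{lemma}

\begin{proof}
Let $\chi$ be an even cutoff to large $|x|$. The function $h=\cM(\chi w)$ is smooth at $0$, has parity $1-j$, and is $\cO(x^{\max\{\sigma-\eta,-1\}-\alpha})$. For $\re p$ slightly larger than $\sigma$ we have $D_j(p)\widetilde{\chi w}(p)=\tilde h(p-\alpha)$. This continues $\widetilde{\chi w}$ meromorphically to $\re p>\max\{\sigma-\eta,-1\}$, with rapid decay on vertical lines. Shift the contour in the inversion formula to the left. Either we meet a pole and obtain $\zeta$, or we improve $\sigma$ and repeat.
\end{proof}

\section{The almost highest wave}\label{sec:inner}

Let $\mathcal Z$ be the real two-dimensional space of the functions $\re(a|x|^{p_*+i\omega})$, $a\in\mathbb C$. They satisfy $f_*\zeta=K\zeta$, and hence $\cM\zeta=0$.

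\begin{lemma}\label{inner}
There is a smooth even solution of $ff'=Lf$ with $f(0)=1$, $f''(0)>0$, $f'>0$ on $(0,\infty)$, and
\begin{equation}\label{tail}
f=f_*+\zeta_0+\cO(x^{p_*-\eta}),\qquad \zeta_0\in\mathcal Z\setminus\{0\}.
\end{equation}
Every solution of $(fw)'=Lw$ with $|w|\lesssim\brk x^{p_0}$ is a linear combination of $Z=xf'-\nu f$ and $f'$.
\end{lemma}

The reduction to a system of ODEs in Step~2 is in the spirit of \cite{Ao}. Step~4 is a version of the uniqueness argument of \cite{FLS}.

\begin{proof}
\step{Step 1: existence.} Send a probability density $g$ on $[\eta,1]$ to the normalization of $K_1g/(\eta^{\nu/2}+\int_0^xg)$ on the same interval. The kernel is weakly singular and bounded below there, so this map is continuous and compact in $L^1$. Schauder's theorem gives a fixed point. After multiplying by a constant and rescaling, we have
\[
fg=1_IK_1g,\qquad f=1+\int_0^xg,\qquad I=[\eta\ell,\ell],\qquad f(\ell)=1+\eta^{-\nu/2}.
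\]
Direct integration gives $\int_0^xK_1(x',y)\,dx'\lesssim y^\nu\min\{1,x^2/y^2\}$. With $B=\sup\brk x^{-\nu}f<\infty$, it follows that
\[
f(x)^2-1\lesssim x^\nu\sum_{n\ge0}2^{n(\nu-2)}f(2^nx)\lesssim B\brk x^{2\nu}.
\]
So $B\lesssim1$, uniformly in $\eta$. If $[x,2x]\subset I$, integrate the equation over this interval. Since $K_1\gtrsim x^{-\alpha}$ on $[x,2x]^2$, we get $f(2x)\gtrsim x^\nu$. The two bounds give $\ell\simeq\eta^{-1/2}$, so $I$ exhausts $(0,\infty)$ as $\eta\to0$.

The functions $K_1g$ are precompact in $L^1_{loc}[0,\infty)$. Indeed $K_1(x,y)\lesssim xy^{-1-\alpha}$ for $y>2x$, so the tails are uniformly small. The functions $f$ are monotone. Hence a subsequence of $g=1_IK_1g/f$ converges in $L^1_{loc}[0,\infty)$. Extending the limit $f$ evenly, we obtain $ff'=Kf'=Lf$ and $f\simeq\brk x^\nu$.

Locally, $f^2/2$ differs from $K$ applied to a cutoff of $f$ by a smooth function. Since $K$ gains $\nu$ derivatives, $f$ is smooth, and rescaling gives $f=\cO(x^\nu)$. The positivity of $K_1$ gives $f'>0$ for $x>0$, and $f''(0)=2\alpha\int_0^\infty y^{-1-\alpha}f'\,dy>0$.

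\step{Step 2: $f/f_*\to1$.} Put $F(t)=e^{-\nu t}f(e^t)$. Let $G$ be a limit of translates $F(\cdot+t_n)$ with $t_n\to\infty$. Then $G\simeq1$, and all its derivatives are bounded. By \eqref{shift},
\[
(\p_t+2\nu)\tfrac12G^2=M_1(-\alpha+\p_t)(\p_t+\nu)G=(\p_t+2\nu)M_0(\nu+\p_t)G.
\]
Since $\rho_0<d<\rho_2$, formula \eqref{series} turns this into
\[
\tfrac12G^2=\sum_{n\text{ even}}\gamma_n\Phi_n,\qquad \rho_n^2\Phi_n-(\p_t+d)^2\Phi_n=G.
\]
Here $\Phi_n$ is the bounded solution; it and each of its derivatives are $O(\brk n^{-2})$. The bounded function
\[
\mathcal E=\tfrac12\sum\gamma_n\big((\rho_n^2-d^2)\Phi_n^2-(\Phi_n')^2\big)-\tfrac13G^3
\]
satisfies $\mathcal E'=2d\sum\gamma_n(\Phi_n')^2$. Thus $\Phi_0'\in L^2$, and so $G'\to0$ at $\pm\infty$. The only positive constant solution is $2M_0(\nu)=c$. Therefore $G\to c$ at both ends, $\mathcal E$ is constant, and $G=c$. This shows that $F\to c$ as $t\to+\infty$.

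\step{Step 3: the expansion.} The difference $w=f-f_*$ solves $\cM w=(w^2/2)'$. Let $H$ be $F-c$ multiplied by a cutoff to $t\ge t_0$. The cutoff creates an error in this equation which is $O(x)$ at $0$ and $O(x^{-1-\alpha})$ at infinity. Inverting $\p_t+2\nu$, we get
\[
\big(M_0(\nu+\p_t)-c\big)H-\tfrac12(F-c)H=O(e^{-\eta|t|}).
\]
The operator $M_0(\nu+\p_t)$ is convolution with an exponentially integrable function. By Lemma~\ref{roots} and Wiener's lemma, the inverse of $M_0(\nu+\p_t)-c$ is bounded on both $L^\infty$ and $e^{-\eta|t|}L^\infty$, for small $\eta$. If $t_0$ is large, a Neumann series gives $H=O(e^{-\eta|t|})$. By interpolation, $w=\cO(x^{\nu-\eta/2})$. Lemma~\ref{asymp} now gives \eqref{tail}, except that $\zeta_0$ might vanish. In particular $Z=\cO(x^{p_*})$. By scaling and translation invariance, $Z$ and $f'$ solve $(fw)'=Lw$.

\step{Step 4: even solutions.} A solution with $|w|\lesssim\brk x^{p_0}$ is smooth and $\cO(x^{p_0})$, by ellipticity. Suppose that it is even. Since $Z(0)=-\nu$, we may subtract a multiple of $Z$ to get $w(0)=0$. Multiply the equation by $w$ and integrate over $x>0$. The part of the kernel of $L$ that couples two positive points is antisymmetric and drops out. What remains is
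\[
\frac12\int_0^\infty f'w^2\,dx=-\alpha\int_0^\infty\!\!\int_0^\infty\frac{w(x)w(y)}{(x+y)^{1+\alpha}}\,dx\,dy.
\]
The computation is justified by truncating $w$, because $2p_0+\nu<0$. The double integral is nonnegative, as $(x+y)^{-1-\alpha}$ is a positive multiple of $\int_0^\infty e^{-tx}e^{-ty}t^\alpha dt$. Hence $w=0$.

\step{Step 5: odd solutions.} If $w$ is odd, then $fw=K_1w$. The quotient $h=w/f'$ is continuous on $[0,\infty)$. Apply Lemma~\ref{asymp} with $V=f-f_*$. The zeros of $D_1$ are real and $f'\sim c\nu x^{-\alpha}$, so $h$ has a finite or infinite limit at infinity. Therefore $h$ attains its supremum or its infimum at some $x_1\ge0$. We have
\[
\int_0^\infty K_1(x_1,y)f'(y)\big(h(y)-h(x_1)\big)\,dy=0,
\]
with $K_1$ replaced by $\p_xK_1(0,y)=2\alpha y^{-1-\alpha}$ if $x_1=0$. So $h$ is constant.

\step{Step 6: $\zeta_0\ne0$.} Consider $\mathcal B=1-f^{-1/2}K_0f^{-1/2}$ on the dual spaces $L^2_\pm=\brk x^{\pm\eta}L^2(0,\infty)$, with $\eta$ small. In the variable $t=\log x$ it becomes $1-F^{-1/2}M_0(p_*+\p_t)F^{-1/2}$. The function $F^{-1}$ tends to $0$ at $-\infty$ and to $1/c$ at $+\infty$. So $\mathcal B$ is a compact perturbation of the direct sum of the identity on $t<0$ and a Wiener--Hopf operator with integrable kernel on $t>0$. On $L^2_-$, the symbol $1-M_0(p_*-\eta+i\tau)/c$ of the latter has no zeros. Hence $\mathcal B$ is Fredholm on $L^2_-$, and its range is the annihilator of its kernel in $L^2_+$.

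If $f^{1/2}w$ lies in that kernel, then $fw=K_0w$. The smoothing property of $K$ gives $|w|\lesssim\brk x^{p_*+\eta}\le\brk x^{p_0}$. By Step~4 the kernel is spanned by $f^{1/2}Z$, so the range has codimension one.

Let $\chi$ be a cutoff to large $x$. For $\zeta\in\mathcal Z$ we have $(f-K_0)(\chi\zeta)=O(\brk x^{-\alpha})$, so $\mathcal B(f^{1/2}\chi\zeta)\in L^2_-$. Since $\dim\mathcal Z=2$, there are $\zeta\ne0$ and $v\in L^2_-$ with $\mathcal B(f^{1/2}\chi\zeta-v)=0$. This element of the kernel is not in $L^2_-$. Hence $f^{1/2}Z\notin L^2_-$ for every small $\eta$, which forces $\zeta_0\ne0$.
\end{proof}

\section{Construction of the profiles}\label{sec:glue}

The singular solution $-f_*$ is itself a profile, since $Af_*=0$. The function $by-f_*$ vanishes only at $0$ and at $y_*=(c/b)^{1/\alpha}$, and its derivative at $y_*$ is $1$. For $0\le\lambda\le1$ define
\[
\|w\|_{X_\lambda}=\sup_{|y|\le y_*/2}r^{-p_0}[w]_m+\|w\|_{\cH^m(|y|>y_*/4)},\qquad |w|_*=\sup\frac{|w|}{r^{p_0}+r}.
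\]
Define $Y_\lambda$ like $X_\lambda$, with $p_0-\alpha$ in place of $p_0$. For $\lambda>0$, the norms of $X_\lambda$ and $Y_\lambda$ are equivalent to that of $\cH^m$.

\subsection{The outer problem}
Put $\cL_*=A+\cM$, acting on functions on $\R\setminus\{0\}$.

\begin{lemma}\label{outer}
Suppose that $w=a|y|^{p_*+i\omega}+v$ solves $\cL_*w\equiv0$, where $a\in\mathbb C$ and $v\in X_0$ is complex valued. Then $a=0$. Moreover $v=0$ if $\alpha\ge\frac12$, and $v$ is a multiple of $b-f_*'$ if $\alpha<\frac12$.
\end{lemma}

\begin{proof}
\step{Step 1: a difference equation.} Use an even cutoff to write $w=w^0+w^\infty$, where $w^0$ has bounded support and $w^\infty$ vanishes near $0$. The function $h=-\cL_*w^0\equiv\cL_*w^\infty$ is smooth near $0$ and $\cO(|y|^{-1-\alpha})$ at infinity. Denote parity components by subscripts. The transforms $\tilde h_j$ are meromorphic in $-1-\alpha<\re p<1$. Their only possible pole there is a simple pole of $\tilde h_0$ at $0$. For $0<\re p<1$ they are the transforms of the components of $h-h(0)$. Hence, for $p_1<\re p<1$,
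\begin{equation}\label{rec}
b(p-\nu)\tilde w_j^\infty(p)+D_{1-j}(p+\alpha)\,\tilde w^\infty_{1-j}(p+\alpha)=\tilde h_j(p).
\end{equation}
This relation continues $\tilde w^\infty_j$ meromorphically from $\re p>p_1$ to $\re p>-1-\alpha$.

The $\tilde w_j^0$ are holomorphic in $\re p<p_0$, except for a simple pole of $\tilde w^0_0$ at $p_*+i\omega$ when $a\ne0$. For $-1-\alpha<\re p<p_*-\alpha$ they satisfy \eqref{rec} with right side $-\tilde h_j$. So the sums $\tilde w_j=\tilde w_j^0+\tilde w_j^\infty$ are meromorphic in $-1-\alpha<\re p<p_0$ and satisfy the homogeneous relation. All these transforms of $w$ are $O(|\im p|^{-m})$ in closed substrips, for large $|\im p|$. Indeed $w$ has $m$ derivatives, $h$ has $m-1$, and $D_j=O(|p|)$.

\step{Step 2: counting poles.} We claim that $\tilde w_0=\tilde w_1=0$. Otherwise neither vanishes identically, and $N=\tilde w_0\tilde w_1$ satisfies
\[
N(p)=S(p)N(p+\alpha),\qquad S(p)=\frac{(p+1)^2}{b^2(p-\nu)^2}\prod_{j=0,1}\big(M_j(p+\alpha)-c\big).
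\]
Choose $\sigma\in(-1,-1+\epsilon)$ so that $N$ has no zero or pole on the boundary of $\Sigma=\{\sigma<\re p<\sigma+\alpha\}$. Note that $-\nu<\sigma+\alpha<p_0$. Let $n_\alpha=3$ if $\alpha\ge\frac12$, and $n_\alpha=2$ otherwise.

By \eqref{rec}, the poles of $\tilde w^\infty$ propagate along chains $(j,p)\to(1-j,p-\alpha)$. Their order can increase, by one, only at the three points $(0,\nu)$, $(1,\nu)$ and $(0,0)$. In particular they are real. Each chain meets $\Sigma$ at most once. If $\alpha<\frac12$, the chain from $(0,0)$ passes through $(1,-\alpha)$ to the right of $\Sigma$, and the factor $D_1(-\alpha)=0$ then lowers the bound on the order by one. Adding the pole of $\tilde w^0_0$, we find that $N$ has at most $n_\alpha+1$ poles in $\Sigma$, counted with multiplicity.

\step{Step 3: the argument principle.} By Lemma~\ref{roots}, $S(\sigma+i\tau)\to c^2/b^2$ as $\tau\to\pm\infty$, and $|\operatorname{Arg}S|\le5/|\tau|$ for large $|\tau|$. This closed curve has winding number $n_\alpha$. Indeed, the rational factor winds twice. The imaginary part of $M_j(\sigma+\alpha+i\tau)-c$ has the sign of $\tau$, so this factor winds once if $M_j(\sigma+\alpha)>c$ and not at all otherwise.

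Let $I(\tau)=\int_\sigma^{\sigma+\alpha}\log|N(x+i\tau)|\,dx$. This function is locally absolutely continuous. Outside a discrete set of $\tau$, the Cauchy--Riemann equations show that $-I'(\tau)$ is the increment of $\arg N$ along the segment of integration. Therefore
\[
I'(\tau)\in\operatorname{Arg}S(\sigma+i\tau)+2\pi\mathbb Z.
\]
On the other hand, $I(\tau)\le-2m\alpha\log|\tau|+C$ for large $|\tau|$, and $2m\alpha>5$. So there are arbitrarily large $\tau_+$ with $I'(\tau_+)<-5/\tau_+$, and then $I'(\tau_+)\le-2\pi+o(1)$. Likewise $I'(\tau_-)\ge2\pi-o(1)$ along a sequence $\tau_-\to-\infty$. In the part of $\Sigma$ between these heights,
\[
2\pi(\#\text{zeros}-\#\text{poles})=I'(\tau_+)-I'(\tau_-)-2\pi n_\alpha+o(1)\le-2\pi(n_\alpha+2)+o(1).
\]
This contradicts Step~2 and proves the claim.

\step{Step 4: conclusion.} Now $\tilde w^0_j=-\tilde w_j^\infty$ has only real poles, so $a=0$. The poles of $\tilde w^\infty$ then lie in $[p_0,\nu]$. By Mellin inversion, $w_j$ is the sum of the residues of $\tilde w^\infty_j(p)y^p$. If $w\ne0$, let $(j,p)$ be a leftmost pole, and use \eqref{rec} at $p-\alpha$. It shows that $D_j\tilde w^\infty_j$ is regular at $p$, or has at most a simple pole if $(j,p)=(1,\alpha)$. The latter case is impossible, as $D_1$ itself has a pole at $\alpha$. Hence $D_j(p)=0$. By Lemma~\ref{roots}, $\alpha<\frac12$, $(j,p)=(1,-\alpha)$, and the pole is simple. In this case $b-f_*'\in X_0$ solves $\cL_*w\equiv0$ and has such a pole. Subtract a multiple of it to remove the pole. By what we have just proved, the difference vanishes.
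\end{proof}

It follows that we may fix $\zeta_1\in\mathcal Z$ such that
\begin{equation}\label{unmatched}
\cL_*(\zeta_1+v)\not\equiv0\qquad\text{for every }v\in X_0.
\end{equation}
Otherwise the real and imaginary parts of $|y|^{p_*+i\omega}$ could both be completed to solutions, and this would give a solution with $a=1$.

\subsection{Uniform linear estimates}
Let $U_\lambda(y)=-\lambda^\nu f(y/\lambda)$, so that $U_\lambda U_\lambda'+LU_\lambda=0$. Its error in \eqref{profile} is $AU_\lambda=\lambda^d\psi_\lambda$, where $|\p^j\psi_\lambda|\lesssim r^{p_*-j}$ by \eqref{tail}. Since $\zeta_0\ne0$, we can choose $\lambda_0$, and multiply $\zeta_1$ by a positive constant, so that for $\lambda_n=\lambda_0e^{-\pi n/\omega}$,
\[
(-1)^n\psi_{\lambda_n}\to A\zeta_1=\cL_*\zeta_1\qquad\text{in }C^\infty_{loc}(\R\setminus\{0\}).
\]
From now on $n$ is large and even, $\lambda\in J_n=[\lambda_{n+1},\lambda_n]$, $X=X_{\lambda_n}$ and $Y=Y_{\lambda_n}$. Since $p_*>p_0-\alpha$, we have
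\begin{equation}\label{psi}
\|\psi_\lambda\|_Y\lesssim1,\qquad\|\psi_{\lambda_n}+\psi_{\lambda_{n+1}}\|_Y\to0.
\end{equation}
For $\phi$ in the ball $B_n=\{\|\phi\|_X\le\lambda_n^{2\nu}\}$ put
\[
\cL w=Aw+(U_\lambda w)'+\phi w'+Lw=Pw'+qw+Lw,\qquad P=by+U_\lambda+\phi,\quad q=U_\lambda'-b\nu.
\]
For $|y|\le y_*$ we have $[\phi]_m\lesssim\lambda^\epsilon r^\nu$. Since $f\simeq\brk x^\nu$ and $U_\lambda\to-f_*$, it follows that $-P\simeq r^\nu$ for $|y|\le\frac34y_*$. Moreover $P$ has a single zero. This zero tends to $y_*$, and at it $P'\to1$ and $q\to-2b\nu$. So Lemma~\ref{energy} applies with $j=m$.

We impose the two conditions
\begin{equation}\label{norm}
w(0)=0,\qquad\begin{cases}w'(0)=0&\text{if }\alpha\ge\frac12,\\ w(y_*)=0&\text{if }\alpha<\frac12.\end{cases}
\end{equation}

\begin{lemma}\label{linear}
For large even $n$, $\lambda\in J_n$, $\phi\in B_n$ and $F\in\cH^m$, there is a unique pair $(w,\theta)\in\cH^m\times\R$ satisfying \eqref{norm} and $\cL w\equiv F+\theta\psi_{\lambda_n}$. It obeys $\|w\|_X+|\theta|\le C\|F\|_Y$, with $C$ independent of $n$, $\lambda$ and $\phi$.
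\end{lemma}

\begin{proof}
The operator $\cL$ has index zero. We have added two conditions and two unknowns, namely $\theta$ and the constant implicit in $\equiv$. So it suffices to prove the estimate.

\step{Step 1.} We show that $\cL w\equiv F$ implies
\begin{equation}\label{basic}
\|w\|_X\lesssim Q,\qquad Q:=\|F\|_Y+|w|_*.
\end{equation}
Testing the equation against a fixed bump function supported away from $0$ bounds the implicit constant by $CQ$. We absorb it in $F$. For $|y|\le y_*/2$, solve for $w'$ and use Lemma~\ref{local} with $p=1$. By interpolation,
\begin{equation}\label{ell}
r^{-p_0}[w]_m\lesssim r^{-p_0}[w]^*_{m-1+\alpha}+Q\lesssim\eta\|w\|_X+C_\eta Q.
\end{equation}
Let $\chi$ vanish for $|y|\le y_*/8$ and equal $1$ for $|y|\ge y_*/4$. On its support, $P$ and $q$ agree with small perturbations of one fixed pair satisfying the hypotheses of Lemma~\ref{energy}. This pair is obtained by modifying $by-f_*$ and $-f_*'-b\nu$ near $0$. So \eqref{garding} gives, uniformly in $n$,
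\[
\|\chi w\|_m\lesssim\|\chi F+P\chi'w+[L,\chi]w\|_m+|w|_*.
\]
The commutator has negative order, and its kernel is singular only on the diagonal over the support of $\chi'$. The right side is therefore bounded by a multiple of $Q+\|w\|_{H^m(y_*/16<|y|<y_*/2)}$. Together with \eqref{ell}, this proves \eqref{basic}.

\step{Step 2.} Suppose that the estimate fails. Along a sequence of even $n\to\infty$ there are solutions with $\|w_n\|_X+|\theta_n|=1$ and $\|F_n\|_Y\to0$. Passing to a subsequence, $\theta_n\to\theta$, and $w_n$ converges locally on $\R\setminus\{0\}$ to some $w\in X_0$. By dominated convergence in \eqref{kernel}, $\cL_*(w-\theta\zeta_1)\equiv0$. So $\theta=0$ by \eqref{unmatched}. Then $w=0$ by Lemma~\ref{outer} and \eqref{norm}, since $b-f_*'(y_*)=1$.

By \eqref{basic}, $|w_n|_*\gtrsim1$. Choose points $y_n$ at which half of this supremum is attained. They are bounded because $p_1<1$, and they tend to $0$ because $w=0$. Let $r_n=r(y_n)$ and $v_n(x)=r_n^{-p_0}w_n(r_nx)$. We may assume that $\lambda/r_n\to\ell\in[0,1]$. Then $v_n$ converges, locally on $\R$ if $\ell>0$ and on $\R\setminus\{0\}$ if $\ell=0$, to a function $v\ne0$ with $|v|\lesssim(\ell^2+x^2)^{p_0/2}$. In the rescaled equation, the terms coming from $A$, $\phi$ and $\psi_{\lambda_n}$ carry the factors $r_n^\alpha$, $\lambda^\epsilon$ and $r_n^{\alpha/2-\epsilon}$. They disappear in the limit. The implicit constant in the limit equation vanishes because $v$ decays.

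If $\ell=0$, then $\cM v=0$. The bounded functions $e^{-p_0t}v_j(e^t)$ are annihilated by the Fourier multipliers $D_j(p_0+i\tau)$, which have no zeros. So $v=0$.

If $\ell>0$, then $v(\ell\,\cdot)$ is a combination of $Z$ and $f'$ by Lemma~\ref{inner}. The condition $v(0)=0$ removes $Z$. If $\alpha\ge\frac12$, the condition $v'(0)=0$ removes $f'$. If $\alpha<\frac12$, the bound on $v$ removes it, since $p_0<-\alpha$. Again $v=0$, a contradiction.
\end{proof}

\subsection{Proof of Lemma~\ref{profiles}}

\step{Step 1: the fixed point.} For $(\phi,\lambda)\in B_n\times J_n$, use Lemma~\ref{linear} to solve
\[
\cL w\equiv\lambda^d(\theta\psi_{\lambda_n}-\psi_\lambda)
\]
subject to \eqref{norm}. By \eqref{psi}, $\|w\|_X\lesssim\lambda^d$. Since $d>2\nu$, we have $w\in B_n$ for large $n$. If $\lambda=\lambda_n$, then $w=0$ and $\theta=1$. If $\lambda=\lambda_{n+1}$, then \eqref{psi} gives $\theta=-1+o(1)$, uniformly in $\phi$.

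Let $\lambda'$ be the point of $J_n$ closest to $\lambda-\theta$. The set $B_n\times J_n$ is convex and weakly compact in $\cH^m\times\R$. The map $(\phi,\lambda)\mapsto(w,\lambda')$ is weakly continuous, because the equation passes to weak limits and its solution is unique. By the Schauder--Tychonoff theorem it has a fixed point. The signs of $\theta$ exclude the endpoints of $J_n$, so $\theta=0$. Since $\phi=w$, the function $U=U_\lambda+w$ solves \eqref{profile}. Statement~2 was checked before Lemma~\ref{linear}. Also $|U'(\lambda)|\simeq\lambda^{-\alpha}\to\infty$.

\step{Step 2: behavior at infinity.} By ellipticity, $U$ is smooth away from the sonic point. For $|y|\ge2y_*$, the equation and Lemma~\ref{local} with $p=1-\epsilon$ give $Aw=O(\lambda^d|y|^{\nu-\epsilon})$. Hence $(|y|^{-\nu}w)'=O(\lambda^d|y|^{-1-\epsilon})$. So the limits $c_\pm$ exist and equal $c+O(\lambda^d)$. The bounds on the derivatives at infinity follow by ellipticity.

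\step{Step 3: smoothness at the sonic point.} Suppose that $U\in H^j_{loc}$ with $j\ge m$. Let $\chi$ be a cutoff with small support, equal to $1$ near the sonic point. With $P=by+U$, the function $v=\chi\p^jU\in L^2$ satisfies
\[
(P\p_y+q_j+L)v=G,\qquad q_j=(j+1)P'-b(1+\nu).
\]
The source consists of smooth decaying commutator terms and of multiples of $\chi\,\p^iU\,\p^{j+1-i}U$ with $2\le i\le j-1$. So $G\in H^1$. Modify $P$ outside the support of $\chi$ so that $\frac12\le P'\le2$ and $P''$ is bounded. Then $q_j-\frac12P'\ge1$ everywhere. By the usual energy estimates, the evolution $S(t)$ generated by $-(P\p_y+q_j+L)$ is well defined and decays exponentially in both $L^2$ and $H^1$. Therefore $v=\int_0^\infty S(t)G\,dt\in H^1$, and $U\in H^{j+1}_{loc}$. By induction, $U$ is smooth. \qed

\section{Control of the unstable modes: proof of Lemma~\ref{shoot}}\label{sec:shoot}

For data in $C_c^\infty$, commuting \eqref{eq} with $x\p_x$ shows by induction that $(x\p_x)^ju\in H^\infty$ for all $j$, locally uniformly during the lifespan. So $W$ is $C^1$ in $s$ with values in every $\cH^j$. It depends continuously on the finitely many parameters used below. The solution continues as long as $W$ is bounded in $\cH^m$.

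\step{Step 1: the linear flow.} Let $\cL W=AW+(UW)'+LW$ and $\Pi F=F-F(0)$. Lemma~\ref{energy} applies to $\cL$ for $j=m$ and $j=m+1$; we take a common $\delta$. Equation \eqref{Weq} reads
\[
\p_sW+\Pi\cL W=\mathcal N,\qquad\mathcal N=-\Pi\big(WW'+R_s(U+W)\big).
\]
The operator $\Pi\cL-\cL$ is bounded and of rank one on $\cH^m$. So the semigroup $S(s)=e^{-s\Pi\cL}$ has essential growth bound at most $-\delta$, since compact perturbations of the generator preserve this bound \cite[Proposition~IV.2.12]{EN}. We restrict $S$ to the invariant subspace $\{W(0)=0\}$.

To the right of any line $\re z=-\delta'>-\delta$, the spectrum of the generator consists of finitely many eigenvalues of finite multiplicity, and the semigroup decays correspondingly on the complementary subspace \cite[Theorem~V.3.1]{EN}. We may therefore choose $0<\gamma_1<\gamma<\gamma_2<\min\{\delta/2,\mu\}$ and a finite-rank projection $P_u$ commuting with $S$, such that
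\[
\|S(s)(1-P_u)\|\lesssim e^{-\gamma_2s},\qquad \tfrac{d}{ds}|S(s)a|\ge-\gamma_1|S(s)a|\quad\text{for }a\in E_u=\operatorname{Ran}P_u.
\]
Here $|\cdot|$ is a suitable Euclidean norm. By density there is a linear map $J$ from $E_u$ to the $C_c^\infty$ functions vanishing at $0$, with $P_uJa=a$. Set $E=JE_u$.

\step{Step 2: the bootstrap.} Let $\eta_0=\eta^2$, $s_0=-\log T$ and $\eta_s=\eta e^{-\gamma(s-s_0)}$. Then $e^{-\mu s}\le\eta\eta_s$. For $a\in E_u$ with $|a|\le\eta$, take
\[
W(s_0)=W_0+J(a-P_uW_0).
\]
Call the solution \emph{trapped} as long as $|P_uW|\le\eta_s$. We claim that a trapped solution satisfies $\|W\|_{m+1}\le B\eta_s$, if $B$ is large and $B^2\eta$ is small.

Assume this bound. By \eqref{mapping}, $\|\mathcal N\|_m\lesssim B^2\eta\eta_s$. Duhamel's formula for $(1-P_u)W$ gives $\|W\|_m\le C\eta_s$, with $C$ independent of $B$. Next use the inner product of Lemma~\ref{energy} on $\cH^{m+1}$. The constants subtracted by $\Pi$ are $O(\|W\|_m+e^{-\mu s})$. Hence
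\[
\tfrac d{ds}(W,W)\le-\delta(W,W)+C\eta_s^2.
\]
Since $2\gamma<\delta$, we get $\|W\|_{m+1}\le C'\eta_s$ with $C'$ independent of $B$. The choice $B=2C'$ proves the claim.

\step{Step 3: shooting.} If a trapped solution reaches $|P_uW|=\eta_s$, then at that time
\[
\tfrac d{ds}\big(|P_uW|-\eta_s\big)\ge(\gamma-\gamma_1-CB^2\eta)\eta_s>0.
\]
Suppose that no solution stays trapped forever. Then the exit time depends continuously on $a$, and it equals $s_0$ when $|a|=\eta$. The value of $\eta P_uW/\eta_s$ at the exit time defines a retraction of the ball $|a|\le\eta$ onto its boundary. This is impossible, so some solution is trapped for all $s$. \qed

\section{Optimality in the dispersive case}\label{sec:opt}

Part~2 of Theorem~\ref{main} is the case $\kappa=1$ of the next lemma. The proof uses a modified energy, as in \cite{HITW}.

\begin{lemma}\label{optimal}
Let $\nu<\sigma<1$ and $1\le\kappa<\alpha/\max\{1-\sigma,\beta\}$. If a smooth solution on $[0,T)$ is bounded in $\cC^\sigma$ and $\|\p_xu\|_{L^\infty}\lesssim(T-t)^{-\kappa}$, then it extends past $T$.
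\end{lemma}

\begin{proof}
Write the symbol of $L+R$ as $i\vartheta+\Upsilon$, with $\vartheta$ odd and $\Upsilon\ge0$ even. Let $v=u_x$, $q=u_{xx}$ and $\mathcal D=\p_t+u\p_x+L+R$, and write $\|\cdot\|$ for the $L^2$ norm. Let $\varphi$ be even and smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. For dyadic $N$ put $v_{\ge N}=\varphi(D/N)v$ and $v_N=P_Nv=v_{\ge N}-v_{\ge2N}$. Since $\mathcal Dv_N=[u,\p_xP_N]v$, we have
\begin{equation}\label{Dq}
\mathcal Dq=-3vq,\qquad\|\mathcal Dv_N\|_{L^\infty}\lesssim N^{1-\sigma}\|v\|_{L^\infty},\qquad\|v_N\|_{L^\infty}\lesssim\min\{N^{1-\sigma},\|v\|_{L^\infty}\}.
\end{equation}
With $I(v)=\int vv_x^2$, the energy identity is $\frac12\frac d{dt}\|q\|^2+\|\Upsilon^{1/2}q\|^2=-\frac52I(v)$. For dyadic $N_1$,
\[
I(v)=O(N_1^{1-\sigma}\|q\|^2)+\sum_{N\ge N_1}I_N,\qquad I_N=I(v_{\ge N})-I(v_{\ge2N}).
\]
The term $I_N$ is a trilinear form in $(v_N,q,q)$. Its symbol on $\xi_1+\xi_2+\xi_3=0$ is $a(\xi/N)$, where
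\[
a(\xi)=\psi(\xi_1)\Big(\varphi(\xi_2)\varphi(\xi_3)+\frac{\xi_1}{\xi_2}\varphi(\xi_2/2)\big(\varphi(\xi_3)+\varphi(\xi_3/2)\big)\Big)
\]
and $\psi\in C_c^\infty(\R\setminus\{0\})$ is even and equals $1$ for $1\le|\xi_1|\le4$.

\step{Step 1: the correction.} Let $\Omega=\sum_i\vartheta(\xi_i)$. For $0<x\le y$ we have $x^\alpha+y^\alpha-(x+y)^\alpha\ge(2-2^\alpha)x^\alpha$, while $R$ contributes $O(N^\beta)$ to $\Omega$. So $|\Omega|\simeq N^\alpha$ on the support of the symbol, for large $N$. Let $B_N$ be the form with symbol $a(\xi/N)/(i\Omega)$. In the variables $\xi_1,\xi_2$,
\[
\frac{a(\xi/N)}{i\Omega}=\frac{\psi(\xi_1/N)}{i\vartheta(\xi_1)}+N^{-\alpha}\varrho_N(\xi/N),\qquad|\p_1^j\p_2^l\varrho_N|\lesssim\brk{\xi_2}^{-\nu-l},
\]
and $\varrho_N$ is supported in $|\xi_1|\simeq1$. Decomposing dyadically in $\xi_2$, we obtain
\[
B_N(f,g,h)=\iiint k_N(x_1,x_2)f(x+x_1)g(x+x_2)h(x)\,dx\,dx_1dx_2,
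\]
where $k_N$ and $\p_i(x_ik_N)$, $i=1,2$, are measures of mass $O(N^{-\alpha})$. Hence
\begin{equation}\label{BN}
|B_N(f,g,h)|\lesssim N^{-\alpha}\|f\|_{L^\infty}\|g\|\|h\|.
\end{equation}

\step{Step 2: its time derivative.} Differentiate $B_N(v_N,q,q)$ in time. The terms with $\vartheta$ give $-I_N$. By \eqref{Dq} and \eqref{BN}, the terms with $\mathcal D$ are $O(N^{\nu-\sigma}\|v\|_{L^\infty}\|q\|^2)$. The three transport terms together apply the vector field
\[
u(x)\p_x+\sum_{i=1,2}\big(u(x+x_i)-u(x)\big)\p_{x_i}
\]
to the product $v_N(x+x_1)q(x+x_2)q(x)$. After integration by parts they obey the same bound.

It remains to treat $\Upsilon$. If $|f_1|\le\frac12$, $|f_1'|\lesssim N$ and $f_2=(1-f_1^2)^{1/2}$, then \eqref{kernel} gives $\|[\Upsilon,f_i]\|_{L^2\to L^2}\lesssim N^\beta$. So $\sum_i\|\Upsilon^{1/2}(f_iq)\|^2\le\|\Upsilon^{1/2}q\|^2+CN^\beta\|q\|^2$. Apply this to normalized translates of $v_N$, and use the Cauchy--Schwarz inequality and $\|\Upsilon v_N\|_{L^\infty}\lesssim N^\beta\|v_N\|_{L^\infty}$. The terms with $\Upsilon$ are then bounded by
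\[
CN^{-\alpha}\|v_N\|_{L^\infty}\big(\|\Upsilon^{1/2}q\|^2+N^\beta\|q\|^2\big).
\]

\step{Step 3: conclusion.} Put $\mathcal E=\frac12\|q\|^2-\frac52\sum_{N\ge N_1}B_N(v_N,q,q)$. Then $\mathcal E=(\frac12+O(N_1^{\nu-\sigma}))\|q\|^2$. If $N_1$ exceeds a large constant $N_0$, the dissipation absorbs the terms containing $\Upsilon^{1/2}q$, and
\[
\mathcal E'\le C\big(N_1^{1-\sigma}+(N_1^{\nu-\sigma}+N_1^{\beta-\alpha})\|v\|_{L^\infty}\big)\mathcal E.
\]
Let $N_1(t)$ be the least dyadic number above $\max\{N_0,(T-t)^{-\kappa/\alpha}\}$. The coefficient of $\mathcal E$ is $O(N_1^{1-\sigma}+N_1^\beta)$, which is integrable on $[0,T)$. Each doubling of $N_1$ multiplies $\mathcal E$ by $1+O(N_1^{\nu-\sigma})$, and the product of these factors converges. So $u$ is bounded in $H^2$, and it extends past $T$.
\end{proof}

\section{The dissipative case}\label{sec:diss}

We use the nonlinear maximum principle of Constantin--Vicol \cite{CV} and Kiselev's time-dependent moduli of continuity \cite{Kis}. The doubling and threshold arguments are modeled on those for semilinear equations \cite{PQS,NST}.

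Cut the kernel of $R$ smoothly at a small distance from the origin. Since $\beta<\alpha$, we can write $|D|^\alpha+R=\mathcal A+\mathcal S$, where
\[
\mathcal Aw(x)=\int k_+(z)\big(w(x)-w(x-z)\big)dz,\quad k_+\simeq|z|^{-1-\alpha},\qquad\mathcal Sw=\Big(\int S\Big)w-S*w,\quad S\in W^{1,1}.
\]
As $S*u_x=S'*u$, the maximum principle gives, for $t\le1$,
\begin{equation}\label{maxp}
\|u(t)\|_{L^\infty}\lesssim\|u_0\|_{L^\infty},\qquad\sup u_x(t)\lesssim\sup u_0'+\|u_0\|_{L^\infty}.
\end{equation}
Let $\varphi_\rho$ be a standard mollifier at scale $\rho$. Since $k_+\gtrsim\rho^{-\alpha}\varphi_\rho$, at a global maximum of $g$ we have
\begin{equation}\label{lower}
\mathcal Ag\gtrsim\rho^{-\alpha}(g-\varphi_\rho*g)\qquad\text{for every }\rho>0.
\end{equation}

\begin{proof}[Proof of part 2 of Theorem~\ref{main}]
We may assume $\nu<\sigma<1$. Let $G=\|u_x\|_{L^\infty}$, and apply \eqref{lower} to $g=\pm u_x$. We have $|\varphi_\rho*g|\le C\rho^{\sigma-1}$; choose $\rho$ so that this bound equals $G/2$. Then
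\[
G'\le G^2+CG-c_0G^{1+\alpha/(1-\sigma)}
\]
for almost every $t$, with $c_0>0$. Since $\alpha>1-\sigma$, $G$ stays bounded.
\end{proof}

\begin{lemma}[A gap in the lifespans]\label{gap}
There is $\epsilon_0\in(0,1)$ such that no solution with $\|u_0\|_{L^\infty}\le\epsilon_0$ has lifespan in $(\frac14,1]$.
\end{lemma}

\begin{proof}
Fix $\sigma\in(\nu,1)$. We will choose $c_1$, $\ell_0$ and $\epsilon_0$ small, in this order. Let $\ell\ge0$ solve $\ell'=-c_1\ell^\nu$ with $\ell(0)=\ell_0$. For small $\ell_0$ it vanishes for $t\ge\frac14$. Set
\[
\Theta(t,h)=c_1\ell_0^{\nu-\sigma}(\ell(t)+h)^\sigma.
\]
We claim that $|u(t,x+h)-u(t,x)|<\Theta(t,h)$ for $h>0$ and $t\le1$, during the lifespan. This bounds the $\cC^\sigma$ norm for $t\ge\frac14$, so the lemma follows from part~2 of Theorem~\ref{main}.

By \eqref{maxp}, the claim holds whenever $\ell+h\ge\ell_0$, if $\epsilon_0$ is small. In particular it holds at $t=0$. If it fails, there is a first time of equality, attained at some finite $x$ and some $h>0$, because $u$ is Lipschitz and decays. Let $g=\pm(u(\cdot+h)-u)$, so that $g(x)=\Theta$, and put $H=\ell+h<\ell_0$.

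For $\rho=C_1H$ with $C_1$ large, $|\varphi_\rho*g|\le Ch\Theta(t,\rho)/\rho\le\Theta/2$. So \eqref{lower} gives $\mathcal Ag(x)\ge c_0H^{-\alpha}\Theta$, with $c_0>0$ independent of $c_1$ and $\ell_0$. At the touching point $u_x(x)=u_x(x+h)=\pm\p_h\Theta$. Also $\p_h\Theta\le c_1H^{-\alpha}$ and $-\p_t\Theta\le c_1H^{-\alpha}\Theta$. Therefore
\[
0\le\p_t(g-\Theta)\le\big((2c_1-c_0)H^{-\alpha}+C\big)\Theta.
\]
This is false if $c_1=c_0/4$ and $\ell_0$ is small.
\end{proof}

\begin{lemma}[A bound on the critical norm]\label{critical}
There is $B_*$ such that every smooth solution on $[0,1]$ with $|u_0|\le1$ and $u_0'\le1$ satisfies $(1-t)[u(t)]_{\cC^\nu}\le B_*$.
\end{lemma}

\begin{proof}
Suppose that the maximum of $(1-t)[u_n(t)]_{\cC^\nu}$ tends to infinity along a sequence of such solutions. Let it be attained at $t_n$, and put $B_n=[u_n(t_n)]_{\cC^\nu}$. Then $[u_n(t)]_{\cC^\nu}\le2B_n$ for $t_n\le t\le(1+t_n)/2$. Choose $x_n$ and $h_n>0$ with
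\[
|u_n(t_n,x_n+h_n)-u_n(t_n,x_n)|\ge\tfrac12B_nh_n^\nu.
\]
By \eqref{maxp}, $h_n\to0$. Let $X_n$ solve $\dot X_n=u_n(t,X_n)$ with $X_n(t_n)=x_n$, and define
\[
v_n(\tau,y)=\frac{u_n(t,X_n(t)+h_ny)-u_n(t,X_n(t))}{B_nh_n^\nu},\qquad t=t_n+\frac{h_n^\alpha}{B_n}\tau.
\]
On time intervals that exhaust $[0,\infty)$ we have $v_n(\tau,0)=0$ and $[v_n]_{\cC^\nu}\le2$. By \eqref{maxp}, $\p_yv_n\le Ch_n^\alpha/B_n$. Moreover
\[
\p_\tau v_n+v_n\p_yv_n\equiv-B_n^{-1}\big(|D|^\alpha+h_n^\alpha R(D/h_n)\big)v_n.
\]
The $y$ derivative of the right side tends to zero in distributions, uniformly in $\tau$. So $\p_yv_n$ is equicontinuous in time with values in distributions. With the H\"older bound and the normalization at $y=0$, this gives a locally uniformly convergent subsequence. Its limit $v$ is continuous and nonincreasing in $y$, and
\[
v(\tau,0)=0,\qquad|v|\le2|y|^\nu,\qquad v(0,1)\le-\tfrac12,\qquad\p_\tau v+\p_y(v^2/2)=a(\tau)
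\]
for some distribution $a$. Averaging over $-\eta<y<0$ gives $a\le\p_\tau\big(\eta^{-1}\int_{-\eta}^0v\,dy\big)$. Letting $\eta\to0$, we get $a\le0$. Hence $G=-\int_0^1v\,dy$ satisfies $G'\ge v(\tau,1)^2/2\ge G^2/2$ and $G(0)>0$. This contradicts $G\le2$.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{main}]
Choose $g\in C_c^\infty$ with $|g|\le\epsilon_0$, $g'\le1$ and $[g]_{\cC^\nu}>B_*$. A bump with a gentle rise and a steep fall will do. Let $u_\theta$ be the solution with datum $\theta g$, and let $T(\theta)$ be its lifespan. The set $\{\theta\in[0,1]:T(\theta)\le1\}$ is closed and does not contain $0$. It contains $1$ by Lemma~\ref{critical}. Let $\theta_*>0$ be its least element.

By Lemma~\ref{gap}, $T(\theta_*)\le\frac14$. For $\theta<\theta_*$, Lemma~\ref{critical} gives $[u_\theta(t)]_{\cC^\nu}\le2B_*$ for $t\le\frac12$. By continuous dependence, $u_{\theta_*}$ obeys the same bound on $[0,T(\theta_*))$. With \eqref{maxp}, it is bounded in $\cC^{1-\alpha}$. By part~2 of the theorem, it is unbounded in $\cC^\sigma$ for every $\sigma>1-\alpha$.
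\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{ADV} N.~Alibaud, J.~Droniou, and J.~Vovelle. Occurrence and non-appearance of shocks in fractal Burgers equations. {\em J. Hyperbolic Differ. Equ.}, 4:479--499, 2007.
\bibitem{Ao} W.~Ao, H.~Chan, A.~DelaTorre, M.~A. Fontelos, M.~d.~M. Gonz\'alez, and J.~Wei. ODE methods in non-local equations. {\em J. Math. Study}, 53, 2020.
\bibitem{BNR} E.~Botelho, K.~T. Nguyen, and M.~Roy. Wave breaking for perturbed Burgers equations. arXiv:2605.17134.
\bibitem{BQ} C.~J. Budd and Y.-W. Qi. The existence of bounded solutions of a semilinear elliptic equation. {\em J. Differential Equations}, 82, 1989.
\bibitem{CCG} A.~Castro, D.~C\'ordoba, and F.~Gancedo. Singularity formations for a surface wave model. {\em Nonlinearity}, 23:2835--2847, 2010.
\bibitem{CMP} K.~R. Chickering, R.~C. Moreno-Vasquez, and G.~Pandya. Asymptotically self-similar shock formation for 1d fractal Burgers equation. arXiv:2105.15128.
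\bibitem{CRS} C.~Collot, P.~Rapha\"el, and J.~Szeftel. On the stability of type I blow up for the energy super critical heat equation. {\em Mem. Amer. Math. Soc.}, 260, 2019.
\bibitem{CV} P.~Constantin and V.~Vicol. Nonlinear maximum principles for dissipative linear nonlocal operators and applications. {\em Geom. Funct. Anal.}, 22, 2012.
\bibitem{CW} P.~Constantin and J.~Wu. Regularity of H\"older continuous solutions of the supercritical quasi-geostrophic equation. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 25:1103--1110, 2008.
\bibitem{CMM} R.~C\^ote, Y.~Martel, and F.~Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. {\em Rev. Mat. Iberoam.}, 27:273--302, 2011.
\bibitem{DDL} H.~Dong, D.~Du, and D.~Li. Finite time singularities and global well-posedness for fractal Burgers equations. {\em Indiana Univ. Math. J.}, 58:807--821, 2009.
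\bibitem{EMV} M.~Ehrnstr\"om, O.~I.~H. M{\ae}hlen, and K.~Varholm. On the precise cusped behaviour of extreme solutions to Whitham-type equations. arXiv:2302.08856.
\bibitem{EW} M.~Ehrnstr\"om and E.~Wahl\'en. On Whitham's conjecture of a highest cusped wave for a nonlocal dispersive equation. arXiv:1602.05384.
\bibitem{EN} K.-J. Engel and R.~Nagel. {\em One-parameter semigroups for linear evolution equations}. Springer, 2000.
\bibitem{FLS} R.~L. Frank, E.~Lenzmann, and L.~Silvestre. Uniqueness of radial solutions for the fractional Laplacian. {\em Comm. Pure Appl. Math.}, 69, 2016.
\bibitem{HX} F.~Hildrum and J.~Xue. Periodic H\"older waves in a class of negative-order dispersive equations. arXiv:2202.07363.
\bibitem{HITW} J.~K. Hunter, M.~Ifrim, D.~Tataru, and T.~K. Wong. Long time solutions for a Burgers--Hilbert equation via a modified energy method. {\em Proc. Amer. Math. Soc.}, 143, 2015.
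\bibitem{Hur} V.~M. Hur. Wave breaking in the Whitham equation. {\em Adv. Math.}, 317:410--437, 2017.
\bibitem{HT} V.~M. Hur and L.~Tao. Wave breaking for the Whitham equation with fractional dispersion. {\em Nonlinearity}, 27:2937--2949, 2014.
\bibitem{Kis} A.~Kiselev. Nonlocal maximum principles for active scalars. {\em Adv. Math.}, 227, 2011.
\bibitem{KNS} A.~Kiselev, F.~Nazarov, and R.~Shterenberg. Blow up and regularity for fractal Burgers equation. {\em Dyn. Partial Differ. Equ.}, 5:211--240, 2008.
\bibitem{KS} C.~Klein and J.-C. Saut. A numerical approach to blow-up issues for dispersive perturbations of Burgers' equation. {\em Phys. D}, 295/296:46--65, 2015.
\bibitem{LF} M.~S. Longuet-Higgins and M.~J.~H. Fox. Theory of the almost-highest wave: the inner solution. {\em J. Fluid Mech.}, 80, 1977.
\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski, and J.~Szeftel. On blow up for the energy super critical defocusing non linear Schr\"odinger equations. arXiv:1912.11005.
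\bibitem{NST} W.-M. Ni, P.~E. Sacks, and J.~Tavantzis. On the asymptotic behavior of solutions of certain quasilinear parabolic equations. {\em J. Differential Equations}, 54, 1984.
\bibitem{OP} S.-J. Oh and F.~Pasqualotto. Gradient blow-up for dispersive and dissipative perturbations of the Burgers equation. arXiv:2107.07172.
\bibitem{PQS} P.~Pol\'a\v cik, P.~Quittner, and P.~Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. {\em Duke Math. J.}, 139, 2007.
\bibitem{SW1} J.-C. Saut and Y.~Wang. The wave breaking for Whitham-type equations revisited. arXiv:2006.03803.
\bibitem{SW2} J.-C. Saut and Y.~Wang. Refined wave breaking for the generalized Fornberg--Whitham equation. arXiv:2602.22924.
\bibitem{Sil} L.~Silvestre. On the differentiability of the solution to an equation with drift and fractional diffusion. {\em Indiana Univ. Math. J.}, 61:557--584, 2012.
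\bibitem{Yang} R.~Yang. Shock formation for the Burgers--Hilbert equation. arXiv:2006.05568.
\end{thebibliography}

\end{document}
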